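\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title{Unfolding Folds for Formal Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed simply connected formal $n$-manifold receives a
nonconstant quasiregular map from $\RR^n$ exactly when its real cohomology
algebra embeds in the exterior algebra of $\RR^n$. Necessity is a theorem of
Heikkil\"a and Pankka, and sufficiency was known up to dimension four. This
classifies the simply connected quasiregularly elliptic manifolds of dimensions
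five and six. It also shows that Gromov's two notions of ellipticity agree for
formal simply connected manifolds. We realize the embedding of algebras by a
folded map, move the folds into a convenient position, and remove them by
surgery.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

A closed oriented Riemannian $n$-manifold $M$ is {\em quasiregularly elliptic}
if there is a nonconstant continuous map $f:\RR^n\to M$, of class
$W^{1,n}_{\mathrm{loc}}$, whose Jacobian satisfies
$\|Df\|^n\le \mathrm{const}\cdot J_f$ almost everywhere. Such a map is called
quasiregular. It plays the part of an entire function with values in $M$. A
Lipschitz map whose Jacobian is bounded below by a positive constant is
quasiregular, and is called a {\em BLD map}~\cite{martio-vaisala}. There is
also a softer notion: $M$ is {\em elliptic} if some Lipschitz map
$f:\RR^n\to M$ satisfies
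\[
   \limsup_{r\to\infty}\ r^{-n}\int_{|x|\le r}J_f>0 \ .
\]
Here the Jacobian may change sign. Gromov asked which simply connected
manifolds are quasiregularly elliptic~\cite{gromov:hyperbolic}, and how the two
notions are related~\cite{gromov:metric}. Their equivalence for closed
manifolds is left open in~\cite{manin-prywes}.

Strong obstructions are known. After the bounds on Betti numbers of
Bonk--Heinonen~\cite{bonk-heinonen} and Prywes~\cite{prywes}, Heikkil\"a and
Pankka~\cite{heikkila-pankka} proved that, if $M$ is quasiregularly elliptic,
then there is an embedding of graded algebras
\begin{equation}
\label{eq:embedding}
   H^*(M;\RR)\hookrightarrow \Lambda^*\RR^n \ .
\end{equation}
Berdnikov, Guth and Manin~\cite{bgm} reached the same conclusion for elliptic
$M$. Constructions are scarcer. In dimension four, the branched coverings of
Rickman~\cite{rickman} and Piergallini--Zuddas~\cite{piergallini-zuddas} give
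the converse for simply connected manifolds. In higher dimensions we know of no
general converse, only of special examples such as spheres, complex projective
spaces and their products.

This paper proves the converse in every dimension for simply connected
manifolds that are formal in the sense of rational homotopy theory. The plan
resembles Cannas da Silva's construction of folded symplectic
forms~\cite{cannas}. There a soft theorem first turns algebraic data into a
genuine structure on an auxiliary space. The manifold is then mapped to that
space with folds, by a theorem of Eliashberg~\cite{eliashberg}, and the freedom
to choose the folds absorbs the remaining obstruction. We likewise proceed in
two steps:
\begin{enumerate}
\item realize the embedding~\eqref{eq:embedding} by a map which is allowed to
fold;
\item use the freedom to choose the folds in order to cancel them.
\end{enumerate}
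Our soft theorem is Manin's shadowing principle~\cite{manin}. Our folds are
piecewise linear, so general position takes the place of Eliashberg's theorem.
The new part is the second step.

Here is the idea of that step. A small ball on which a map reverses orientation
can be cancelled against a ball with the same image on which it preserves
orientation: delete both and glue the two boundaries. This adds a handle to
the domain. To cancel all folds we need many more unfolded sheets than folded
ones over each point of $M$. We arrange this by pushing the folds close to a
hypersurface of $M$, and by using different hypersurfaces in different parts of
$\RR^n$. The outcome is a branched covering of $M$ by $\RR^n$ with handles.
Each handle is then removed by surgery on a circle that doubly covers an arc.

Fix an $n$-form $\omega$ on $M$ with integral 1. We say that a Lipschitz map
$f:\RR^n\to M$ has {\em uniformly positive degree} if there is $c>0$ such that
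$\int_q f^*\omega\ge c\,r^n$ for every cube $q$ with sides parallel to the axes
and sufficiently large side length $r$. By Stokes' theorem this does not depend
on $\omega$. Every BLD map has this property.

\begin{theorem}
\label{theorA}
Let $M$ be a closed simply connected oriented Riemannian manifold of dimension
$n\ge4$. If there is a Lipschitz map $\RR^n\to M$ of uniformly positive degree,
then there is a BLD map $\RR^n\to M$.
\end{theorem}

For a formal manifold, the hypothesis follows from~\eqref{eq:embedding}. We
thus obtain:

\begin{theorem}
\label{theorB}
Let $M$ be a closed simply connected formal Riemannian manifold of dimension
$n\ge2$. The following are equivalent:
\begin{enumerate}
\item[(i)] $H^*(M;\RR)$ embeds in $\Lambda^*\RR^n$ as a graded algebra;
\item[(ii)] there is a BLD map $\RR^n\to M$;
\item[(iii)] $M$ is quasiregularly elliptic;
\item[(iv)] $M$ is elliptic.
\end{enumerate}
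\end{theorem}

For such $M$, condition (i) characterizes the {\em scalable} manifolds
of~\cite{berdnikov-manin,bgm}. So every closed simply connected scalable
manifold is quasiregularly elliptic. By Miller's theorem~\cite{miller}, a closed
$(k-1)$-connected manifold of dimension at most $4k-2$ is formal ($k\ge2$).
Hence Theorem~B covers all closed simply connected manifolds of dimension at
most six.

\begin{corollary}
\begin{enumerate}
\item[(a)] A closed simply connected 5-manifold is quasiregularly elliptic if
and only if $b_2\le4$.
\item[(b)] A closed $(k-1)$-connected $2k$-manifold, $k\ge2$, is quasiregularly
elliptic if and only if $b_k\le\binom{2k}{k}$ for $k$ odd, or
$b_k^\pm\le\frac12\binom{2k}{k}$ for $k$ even.
\item[(c)] A closed simply connected manifold is quasiregularly elliptic if it
has a metric for which products of harmonic forms are harmonic. This includes
all simply connected compact symmetric spaces and all simply connected rational
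homology spheres.
\end{enumerate}
\end{corollary}

For instance, the quaternionic projective spaces, the Cayley plane and the
simply connected compact Lie groups are quasiregularly elliptic. We do not
decide whether Gromov's two notions agree for nonformal manifolds, or for
manifolds with infinite fundamental group.

Several ingredients have classical ancestors. Cancelling preimages of opposite
signs goes back to Hopf. Surgery on a circle covering an arc is Montesinos'
trick~\cite{montesinos}. In dimension three, Berstein and
Edmonds~\cite{berstein-edmonds} realized curves as lifts of arcs, and
Edmonds~\cite{edmonds} deformed maps to branched coverings. For dimension four
see also~\cite{bpz}, and for constructions with spherical targets
see~\cite{pankka-wu}.

The paper is organized as follows. \S~\ref{sec:folded} sets up folded maps and
the bookkeeping that keeps distortion bounded; \S~\ref{sec:forms} turns an
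embedding of algebras into a Lipschitz map; \S~\ref{sec:position} positions the
folds; \S~\ref{sec:unfolding} trades them for handles and finds the circles for
surgery; \S~\ref{sec:proof} completes the proofs.

\section{Folded Maps}
\label{sec:folded}

Until the proof of Theorem~A is complete, $M$ is a closed simply connected
oriented Riemannian manifold of dimension $n\ge4$. Fix a smooth triangulation
$T$ of $M$, with $(n-1)$-skeleton $K$. Outside \S~\ref{sec:forms}, all maps,
balls and homeomorphisms are piecewise linear unless they are called Lipschitz
or BLD. We use the following standard facts from~\cite{rourke-sanderson}:
general position, uniqueness of regular neighborhoods, and Newman's theorem that
the closure of the complement of an $n$-ball in $S^n$ is a ball.

\begin{definition}
A map from an oriented $n$-manifold to $M$ is {\em folded} if it is injective
on each simplex of some triangulation. An $n$-simplex is then {\em positive} or
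{\em negative} according to whether the map preserves or reverses its
orientation. The map is {\em unfolded} if there are no negative simplices.
\end{definition}

The folds are the $(n-1)$-simplices that separate a positive simplex from a
negative one.

To control distortion we allow only finitely many local pictures. Fix a lattice
of cubes in $\RR^n$. A {\em tiled manifold} is obtained by replacing each cube
by a compact connected manifold with the same boundary, called a {\em tile}.
Distances in it are measured by the lattice distance between tiles. The data we
consider on it are the tiles themselves, maps to $M$, triangulations, families
of curves, and homeomorphisms that move points a bounded distance. Such data
have {\em finite type} if, up to lattice translations, they take only finitely
many forms on the tiles.

All our constructions consist of choices made in regions of bounded size. We
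always make the same choice in regions whose data differ by a translation. When
the regions overlap, we sort them by their positions modulo a large integer, so
that regions in one class are disjoint, and treat the finitely many classes in
turn. These conventions preserve finite type.

\begin{lemma}
\label{lem:bld}
An unfolded map $\RR^n\to M$ of finite type is BLD.
\end{lemma}

Indeed, up to translation such a map is made of finitely many
orientation-preserving smooth embeddings of compact simplices.

\begin{lemma}
\label{lem:generic}
Let $f:\RR^n\to M$ be finite-to-one on a subpolyhedron $A$. Suppose that the
restrictions of $(f,A)$ to the unit lattice cubes belong, up to translation, to
a finite list. Then, for each $\varepsilon>0$, there is a folded map which is
$\varepsilon$-close to $f$, equals $f$ on $A$, and whose restrictions to the
unit cubes belong to a finite list depending only on the first list and on
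$\varepsilon$.
\end{lemma}

\begin{proof}
Proceed by induction on the dimension of the faces of the lattice. On a face,
extend the small perturbation already chosen on its boundary, keeping the map
fixed on $A$. Then make it finite-to-one by general position, relative to $A$
and to the boundary. The choice depends only on the restriction of $(f,A)$ to
that face.
\end{proof}

\section{From Forms to Maps}
\label{sec:forms}

Let $m:\cM\to\Omega^*(M)$ be the real minimal model of $M$, and fix a basis for
its generators of degree at most $n$. We need the following special case of the
shadowing principle.

\begin{proposition}[{\cite[\S 4]{manin}}]
For each $L$ there is $C$ with the following property. Let $Y$ be a finite
$n$-dimensional simplicial complex with the standard metric on simplices. Let
$\varphi:\cM\to\Omega^*(Y)$ be a homomorphism of differential graded algebras,
homotopic to one induced by a map $Y\to M$, whose values on the basis have sup
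norm at most $L$. Then there are a $C$-Lipschitz map $g:Y\to M$ and a homotopy
$\Psi:\cM\to\Omega^*(Y\times[0,1])$ from $g^*m$ to $\varphi$, whose values on
the basis have sup norm at most $C$.
\end{proposition}

What matters for us is that $C$ does not depend on $Y$.

\begin{lemma}
\label{lem:forms}
If $M$ is formal and $H^*(M;\RR)$ embeds in $\Lambda^*\RR^n$, then there is a
Lipschitz map $\RR^n\to M$ of uniformly positive degree.
\end{lemma}

\begin{proof}
Formality gives a quasi-isomorphism $\cM\to H^*(M;\RR)$. Composing it with the
embedding, we get a homomorphism $\varphi$ from $\cM$ to the forms with constant
coefficients on $\RR^n$. Choose a closed $w\in\cM^n$ such that $\omega=m(w)$ has
integral 1. After a reflection of $\RR^n$ if necessary,
$\varphi(w)=c\,dx_1\wedge\dots\wedge dx_n$ with $c>0$.

Let $Y_S=[-S,S]^n$, for a positive integer $S$, with the standard triangulation
of the unit lattice. Since $Y_S$ is contractible, the restriction of $\varphi$
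to it is homotopic to the homomorphism induced by a constant map. The
proposition gives maps $g_S:Y_S\to M$ with Lipschitz constants independent of
$S$. Integrating $\Psi(w)$ over $[0,1]$ shows that $g_S^*\omega-\varphi(w)$ has
a primitive bounded independently of $S$. Hence, for every cube $q\subset Y_S$
of side $r$,
\[
   \Big|\int_q g_S^*\omega-c\,r^n\Big|\le C'r^{n-1} \ ,
\]
with $C'$ independent of $S$ and $q$. A subsequence of the $g_S$ converges
locally uniformly to a Lipschitz map on $\RR^n$. The inequality passes to the
limit by the weak continuity of Jacobians.
\end{proof}

\section{Positioning the Folds}
\label{sec:position}

From now on we assume that there is a Lipschitz map $\RR^n\to M$ of uniformly
positive degree. We first confine all folding to a neighborhood of $K$.

For each $n$-simplex $\tau$ of $T$, fix a smaller concentric closed simplex
$\tau^\circ\subset\Int\tau$. A {\em sheet} of a map over a ball in $M$ is a
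component of its preimage which is mapped onto it by an orientation-preserving
homeomorphism.

\begin{lemma}
\label{lem:sheets}
There is a folded map $f:\RR^n\to M$, of finite type for the unit lattice, such
that each $f^{-1}(\tau^\circ)$ is a union of sheets, and the interior of each
unit cube contains a sheet over each $\tau^\circ$.
\end{lemma}

\begin{proof}
After rescaling $\RR^n$, the given map has a simplicial approximation $f_0$ with
respect to the standard triangulation of the unit lattice and $T$. The two maps
are joined by a Lipschitz homotopy. By Stokes' theorem, $f_0$ also has uniformly
positive degree.

For a lattice cube $q$ of side $r$, write $f_{0*}[q]=\sum_\tau d_\tau\tau$. The
boundary of this chain has coefficients $O(r^{n-1})$, so the integers $d_\tau$
differ from one another by $O(r^{n-1})$. Therefore
\[
   d_\tau=\int_q f_0^*\omega+O(r^{n-1}) \ ,
\]
uniformly in $q$. Fix $r$ so large that always $d_\tau\ge1$. Rescale so that the
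cubes of the lattice $r\ZZ^n$ become the unit cubes.

The complex $K$ is simply connected. By the relative Hurewicz theorem,
$\pi_n(M,K)$ is free abelian on the $n$-simplices, and the class of $f_0|_q$ is
$\sum d_\tau\tau$. So $f_0|_q$ is homotopic, relative to $\partial q$, to a map
of the following kind: for each $\tau$ it sends $d_\tau$ disjoint interior balls
onto $\tau$ by orientation-preserving homeomorphisms, and it sends the rest of
$q$ into $K$. Make this replacement in every cube.

Finally apply Lemma~\ref{lem:generic}, with $A$ the preimage of concentric
simplices slightly larger than the $\tau^\circ$. For small $\varepsilon$, no new
point is mapped to any $\tau^\circ$.
\end{proof}

\begin{definition}
A folded map is {\em paired} on a cube $Q$ if there are finitely many $n$-balls
$B_i,B_i'\subset Q$ such that:
\begin{enumerate}
\item the $B_i$ have disjoint interiors, and their union is the union of the
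negative simplices in $Q$;
\item the $B_i'$ lie in $\Int Q$, and are disjoint from one another and from all
the $B_j$;
\item the map embeds $B_i$ and $B_i'$, and they have the same image.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:paired}
There is a folded map $\RR^n\to M$ which has finite type for some lattice of
cubes and is paired on each of these cubes.
\end{lemma}

\begin{proof}
Let $f$ be as in Lemma~\ref{lem:sheets}. The order in which the constants are
chosen is important.

Choose a subdivision $T_1$ of $T$ for which $f$ is simplicial, with each unit
cube divided into at most $\mu$ simplices of dimension $n$. Let $T_m$ be the
$m$-fold edgewise subdivision of $T_1$~\cite{edgewise}. Its mesh tends to zero,
and its $n$-simplices can be colored with $\nu$ colors, where $\nu$ is
independent of $m$, so that simplices of one color are disjoint. Pull $T_m$ back
by $f$. In each unit cube, at most $\mu$ simplices lie over a given $n$-simplex
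of $T_m$. So, for every $m$:
\begin{equation}
\label{eq:colors}
\parbox{0.8\textwidth}{the negative simplices in a union of $V$ unit cubes can
be colored with $\mu\nu V$ colors, so that those of one color have disjoint
images.}
\end{equation}
All these images lie in $P=M\setminus\bigcup_\tau\Int\tau^\circ$.

Put $N'=n+n\mu\nu+1$, and choose $k$ with $N=k^n\ge(n+1)N'$. There are
homeomorphisms $g_1,\dots,g_N$ of $M$, isotopic to the identity, such that no
point lies in $n+1$ of the sets $P_j=g_j(P)$. Indeed, general position achieves
this for copies of $K$, and $P$ can be isotoped into any neighborhood of $K$.
Fix isotopies $g_{j,t}$ from the identity to $g_j$.

Cover $M$ by the open vertex stars $U_a$ of the barycentric subdivision of a
triangulation, chosen so fine that each $U_a$ meets at most $n$ of the $P_j$.
The {\em type} of $U_a$ is the dimension of the simplex whose barycenter is its
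center. There are $n+1$ types, and distinct stars of one type are disjoint. Fix
$m$ so that, for all $j$ and all $\sigma\in T_m$, the set $g_j(\sigma)$ lies in
some $U_a$.

Let $\ell$ be a large integer. Divide $\RR^n$ into cubes $Q$ of side $k\ell$,
and divide each $Q$ into $N$ {\em blocks} of side $\ell$. On the $j$th block,
replace $f(x)$ by $g_{j,t(x)}(f(x))$, where $t(x)$ is the minimum of 1 and the
distance from $x$ to the boundary of the block. The new map equals $g_j\circ f$
on an {\em inner cube} of volume $V=(\ell-2)^n$, and equals $f$ on the boundary
of the block. Its restrictions to unit cubes belong to a finite list
independent of $\ell$.

By Lemma~\ref{lem:generic}, we make the new map folded without changing it on
the inner cubes. Subdivide the remaining unit cubes into simplices, each
embedded with image in some $U_a$. This takes at most $\mu'$ simplices of
dimension $n$ per unit cube, with $\mu'$ independent of $\ell$. In each $Q$
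there are therefore at most $2nN\mu'\ell^{n-1}$ of them outside the inner cubes.
Fix $\ell$ so that this number is at most $V$. Call the resulting map $f'$.

We now pair $f'$ on $Q$. The $B_i$ are the negative simplices, those in the
inner cubes being taken from the pullback of $T_m$. Assign each of them to a
star $U_a$ containing its image. The simplices assigned to a given $U_a$ come
from at most $n$ inner cubes, together with at most $V$ further simplices. By
\eqref{eq:colors}, they can be colored with $(n\mu\nu+1)V$ colors so that those
of one color have disjoint images.

Split the blocks of $Q$ into $n+1$ groups, one for each type, with at least $N'$
blocks in each group. In the group for the type of $U_a$, at least
$N'-n=n\mu\nu+1$ blocks have $P_j\cap U_a=\emptyset$. For such a block, $U_a$
lies in the interior of a single $g_j(\tau^\circ)$, and the inner cube contains
at least $V$ sheets over that ball. Thus we can give each color used at $U_a$
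its own sheet. If $B_i$ is assigned to $U_a$, let $B_i'$ be the preimage of
$f'(B_i)$ in the sheet given to its color.

Each $B_i'$ lies in the interior of a sheet, so it misses $\partial Q$ and all
negative simplices. Two balls $B_i'$ belonging to the same star either lie in
different sheets or have disjoint images. Two balls belonging to different stars
of one type have disjoint images. Two balls belonging to stars of different
types lie in different blocks. So the $B_i'$ are pairwise disjoint.
\end{proof}

\section{Unfolding}
\label{sec:unfolding}

We now cancel the paired balls.

\begin{lemma}
\label{lem:handles}
There are a tiled manifold $X$ and an unfolded map $p:X\to M$, both of finite
type, such that each tile is homeomorphic, relative to its boundary, to the
connected sum of a cube with finitely many copies of $S^1\times S^{n-1}$.
\end{lemma}

\begin{proof}
Take the map $f'$ of Lemma~\ref{lem:paired} and one of its cubes $Q$. Attach an
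outer collar to $Q$, so that all the balls are interior. For $i=1,2,\dots$ in
turn, delete the interiors of $B_i$ and $B_i'$, and identify points of
$\partial B_i$ and $\partial B_i'$ that have the same image under $f'$.

A point of $B_i'$ belongs to no other ball, and not to the collar. Hence, after
each step, the remaining pairs are still pairs of disjoint embedded balls, and
the collar is still embedded. Since $f'$ reverses orientation on $B_i$ and
preserves it on $B_i'$, each step adds an orientable handle. That is, it takes
the connected sum with $S^1\times S^{n-1}$.

At the end remove the collar. By Newman's theorem applied to links, what remains
is a manifold $Q'$ with boundary $\partial Q$. Removing a collar does not change
the homeomorphism type. The map $f'$ descends to $Q'$, has the same boundary
values, and has no negative simplices. These manifolds $Q'$ are the tiles.
\end{proof}

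Fix these connected sum decompositions. In each summand $S^1\times S^{n-1}$, the
circle $S^1\times\{\mathrm{pt}\}$ will be called a {\em core}. The cores
represent independent classes in $H_1(X;\ZZ)$.

Surgery on the cores would give back $\RR^n$. To carry the map along, we need
to replace them by circles of a special kind.

\begin{definition}
Let $p:X\to M$ be unfolded. A circle $c\subset X$ is {\em symmetric} if it is a
component of $p^{-1}(\alpha)$ for an embedded arc $\alpha\subset M$, and
consists of two lifts of $\alpha$ that meet only at their ends. We require that
$p$ be a local homeomorphism at the other points of $c$, and be modeled on
$(z,u)\mapsto(z^2,u)$, with $z\in{\mathbb C}$ and $u\in\RR^{n-2}$, at the two
ends.
\end{definition}

\begin{lemma}
\label{lem:circles}
There is an unfolded map $p_1:X\to M$ of finite type with the following
property. Each core $s$ is homotopic, within a uniformly bounded distance of
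itself, to a symmetric circle $c(s)$. These circles form a family of finite
type, lie over finitely many disjoint arcs, and are disjoint from one another
and from the cores.
\end{lemma}

\begin{proof}
Triangulate so that $p$ is simplicial. The two $n$-simplices at each
$(n-1)$-simplex of $X$ are positive, so $p$ is a covering over the complement of
the $(n-2)$-skeleton. In particular it induces a covering of dual graphs. It
maps each dual 2-cell $\widetilde D$ of $X$ onto a dual 2-cell $D$ of $M$ as the
cone on a covering of circles. By finite type, the degrees of these coverings
are at most some $k_0$.

Fix a vertex $y$ of the dual graph $G$ of $M$, and let $F=p^{-1}(y)$. A {\em
lasso} is a loop at $y$ which follows a path in $G$, its {\em tail}, to the
boundary of a dual 2-cell $D$, goes once around that boundary, and returns along
the tail. Because $M$ is simply connected, lassos generate $\pi_1(G,y)$. Fix
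finitely many that do. A lift of one of them stays in the union of a cell
$\widetilde D$ and the lifts of the tail that end on $\widetilde D$. Call this
union a {\em spider}. Spiders have bounded diameter, say at most $\Lambda_0$.

Each core $s$ is homotopic to a loop in the dual graph of $X$ through a point of
$F$. Writing its projection as a word in the lassos, we find that $s$ is
homotopic to a closed chain of lifts of lassos and their inverses. By finite
type, the chain and the homotopy stay within some distance $\Lambda_1$ of $s$.
Color the dual 2-cells of $X$ with finitely many colors, in a pattern of finite
type, so that distinct cells within distance $\Lambda_1+3\Lambda_0$ of one core
have different colors.

We next separate the branching. In the interior of each $D$, mark $k_0-1$ points
for each color, all distinct. If $\widetilde D\to D$ has degree $k$, replace it
by a branched covering with the same boundary values and with $k-1$ simple
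branch points, lying over distinct marked points of the color of $\widetilde D$.
Let $\widetilde\rho$ be the $(n-2)$-simplex dual to $\widetilde D$. Extend the
new map to the join $\partial\widetilde\rho*\widetilde D$ as its join with
$p|_{\partial\widetilde\rho}$. These joins have disjoint interiors, and the map
is unchanged on their boundaries. We obtain an unfolded map $p_1$ of finite
type, equal to $p$ on the dual graph. It is a covering outside a polyhedron
$B\subset M$, made of the $(n-3)$-skeleton and the joins of the marked points
with the boundaries of the corresponding $(n-2)$-simplices. Near each marked
point, $B$ is a locally flat submanifold of codimension two.

In the complement of $B$, each lasso is a product of {\em elementary lassos}.
An elementary lasso follows the tail, continues along an arc in $D$ toward one
marked point, circles that point, and returns. Consider its lift from $x\in F$.
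There are two cases.
\begin{itemize}
\item The lift of the tail and the arc ends at a point where $p_1$ is a local
homeomorphism. Then the lift of the elementary lasso is a loop, contractible in
its spider.
\item It ends at a branch point $z$, which is reached in the same way from
exactly one other point $x'\in F$. Then the lift is homotopic in its spider to
the path from $x$ to $x'$ through $z$. Call this path an {\em edge}.
\end{itemize}
Thus every lift of a lasso is homotopic in its spider to a product of edges. It
follows that the graph with vertex set $F$ and these edges is connected. It is
also infinite. Moreover, each core $s$ is homotopic to a closed chain of edges
$e_1\cdots e_r$, lying in the spiders of its original chain. Here $r\ge1$,
because $s$ is essential.

Since the graph is connected and infinite, some edge $e$ joins a vertex $x$ of
this chain to a vertex $x'$ outside it. Renumber the chain cyclically to start
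at $x$. Let $\lambda_i$ be the elementary lasso that gives $e_i$. Then
$\lambda_1\cdots\lambda_r$ lifts from $x$ to a loop homotopic to the chain.

We claim that each $\lambda_i$ lifts from $x'$ to a loop contractible in its
spider. The lift of its tail from $x'$ ends on some cell $\widetilde D'$. If
this is the cell containing the branch point of $e_i$, then the claim holds
because $x'$ is not an endpoint of $e_i$. Otherwise the two cells have different
colors, as both are within distance $\Lambda_1+3\Lambda_0$ of $s$. Then
$\widetilde D'$ has no branch point over the marked point circled by
$\lambda_i$, and the claim holds again.

Let $\beta$ be the path from $y$ to a marked point whose lifts from $x$ and $x'$
form $e$, and let $z$ be their common endpoint. The path
\[
   \alpha=\beta^{-1}\lambda_1\cdots\lambda_r\,\beta
\]
has two lifts starting at $z$, and both end at $z$. One passes through $x$ and
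goes around the chain. The other passes through $x'$ and is contractible.
Together they form a closed curve homotopic to $s$ within a bounded distance.

Only finitely many paths $\alpha$ occur. Perturb them, keeping their interiors
off $B$ and sliding their endpoints slightly along $B$. Since $n\ge4$, we can
make them disjoint embedded arcs that miss the finitely many curves $p_1(s)$.
The two lifts now form a symmetric circle $c(s)$, disjoint from the cores. The
circles of distinct cores have distinct homology classes. So they are distinct
components of the preimage of the union of the arcs, and hence are disjoint.
\end{proof}

\section{Conclusion of the Proof}
\label{sec:proof}

We keep the notation of Lemma~\ref{lem:circles}.

First we move the symmetric circles to the cores. For each tile, choose a
union $\Omega$ of nearby tiles, of bounded size, whose interior contains the
homotopies from $c(s)$ to $s$ for all cores $s$ of that tile. Since $n\ge4$,
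each homotopy can be made to miss all the other circles and cores. In a manifold
of dimension at least four, homotopic embedded circles are ambient isotopic with
compact support. So there is a homeomorphism supported in $\Omega$ which takes
$c(s)$ to $s$ and fixes all the other circles and cores. Treat the tiles in
finitely many classes, with the sets $\Omega$ in each class disjoint. We obtain
a homeomorphism $H:X\to X$ of finite type with $H(c(s))=s$ for every $s$.

Next we do surgery on the map. Choose thin disjoint regular neighborhoods
$N_\alpha$ of the finitely many arcs. Each meets $B$ in two unknotted discs at
the ends of $\alpha$, so that
\[
   (N_\alpha,N_\alpha\cap B)\cong
   (D^2,\{\text{two points}\})\times D^{n-2} \ .
\]
Let $W_s$ be the component of $p_1^{-1}(N_\alpha)$ containing $c(s)$. It is a
regular neighborhood of $c(s)$, and it is the double covering of $N_\alpha$
branched along both discs. By finite type, we can take the $N_\alpha$ so thin
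that $H(W_s)$ lies in the summand of $s$.

Here is a model for this covering. Write
\[
   S^n=\partial(D^2\times D^{n-1})
   =(S^1\times D^{n-1})\cup(D^2\times S^{n-2}) \ ,
\]
and let $\iota$ change the sign of one coordinate in $D^2$ and of one coordinate
in $D^{n-1}$. Then $S^n/\iota$ is a sphere. The quotient map on
$S^1\times D^{n-1}$ is the product of $D^{n-2}$ with the double covering of a
disc by an annulus. So it is equivalent to $W_s\to N_\alpha$. By Newman's
theorem, $(D^2\times S^{n-2})/\iota$ is a ball as well. Identify it with
$N_\alpha$ by extending the identification of their boundaries.

We may therefore replace each $W_s$ by $D^2\times S^{n-2}$, mapped to
$N_\alpha$ by the quotient map. This gives a manifold $X_1$ and an unfolded map
$p_2:X_1\to M$.

It remains to recognize $X_1$. By means of $H$, it is obtained from $X$ by one
surgery in each summand, on a regular neighborhood of the core. The manifold
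$S^1\times S^{n-1}$ is the double of any such neighborhood. So, whatever the
parametrization of the neighborhood, the surgery turns it into
$(S^1\times D^{n-1})\cup(D^2\times S^{n-2})=S^n$. Each tile thus becomes a cube
again, relative to its boundary. There are finitely many forms of the tile, of
the surgeries in it, and of the map from it to $M$. Choose a homeomorphism with
the cube for each form. Then $p_2$ becomes an unfolded map $\RR^n\to M$ of
finite type, which is BLD by Lemma~\ref{lem:bld}. This proves Theorem~A.

\begin{proof}[Proof of Theorem~B]
A BLD map is quasiregular and has positive asymptotic degree, so (ii) implies
(iii) and (iv). The implications from (iii) to (i) and from (iv) to (i) are the
theorems of~\cite{heikkila-pankka} and~\cite{bgm} quoted in
\S~\ref{sec:introduction}. For $n\ge4$, Lemma~\ref{lem:forms} and Theorem~A show
that (i) implies (ii). For $n\le3$, the manifold is a sphere, and (ii) follows
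by lifting a branched covering $T^n\to S^n$ to $\RR^n$.
\end{proof}

\begin{proof}[Proof of the Corollary]
The manifolds in (a) and (b) are formal by~\cite{miller}, so it suffices to test
condition (i).

In (a) we have $H^4(M;\RR)=0$. So $H^2(M;\RR)$ must map onto a subspace of
$\Lambda^2\RR^5$ in which all products vanish. The elements of such a subspace
are decomposable, and their planes meet pairwise. These planes then contain a
common line or lie in a common 3-space, so the subspace has dimension at most 4.
Conversely, if $b_2\le4$, send a basis of $H^2$ to the forms $e_1\wedge e_j$,
for $2\le j\le b_2+1$, and the dual basis of $H^3$ to their Hodge stars.

In (b), condition (i) says that the intersection form embeds, up to a nonzero
factor, in the wedge pairing on $\Lambda^k\RR^{2k}$. That pairing is symplectic
for $k$ odd and has signature zero for $k$ even.

In (c), the harmonic forms make up a subalgebra isomorphic to the cohomology, so
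the manifold is formal. Evaluation at a point maps this subalgebra to
$\Lambda^*\RR^n$. The map is nonzero on the volume form, hence injective by
Poincar\'e duality.
\end{proof}

\begin{remark}
When the initial map is periodic, all our choices can be made periodic for a
sublattice. For $n=4$ this recovers the branched coverings
$T^4\to\#_3(S^2\times S^2)$ of~\cite{piergallini-zuddas}. The earlier
paper~\cite{pankka-souto} asserts that no such covering exists. That assertion
conflicts with both constructions, and nothing from that paper is used here.
\end{remark}

A map from $\RR^n$ lifts to the universal covering of its target. So Theorem~B
also applies to a closed oriented manifold with finite fundamental group and
formal universal covering, with condition (i) imposed on that covering.

\end{document}
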